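# Gross–Pitaevskii Dynamics with Hard Cores, for All Times and with Optimal Rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the time dependent Gross–Pitaevskii equation for every repulsive radial interaction with finite scattering length, hard spheres included. The initial state need only be condensed and have bounded energy per particle, and the convergence is uniform on the whole time axis. For interactions of finite range and well prepared initial states, the number of particles outside the condensate is bounded uniformly in the particle number and in time. This bound is optimal.

---

A dilute Bose–Einstein condensate is usually observed by opening the trap and imaging the cloud after a long flight. The Gross–Pitaevskii (GP) theory describes the expansion by a single orbital, which solves
$$i\partial_t\varphi_t=-\Delta\varphi_t+8\pi a|\varphi_t|^2\varphi_t,\qquad \|\varphi_t\|_2=1. \tag{1}$$
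The interaction enters only through its scattering length $a$. A derivation of (1) should therefore cover hard spheres, and its error should not deteriorate during the flight.

Erdős, Schlein and Yau derived (1) at fixed times, first for weak smooth potentials $V$ [1] and then without the weakness assumption [2]. Rates were obtained by Pickl [3] and by Benedikter, de Oliveira and Schlein [4]. Brennecke and Schlein [5] proved the optimal bound $C_t/N$ on the depletion for $V\in L^3$, and Brennecke and Kroschinsky [6] extended it to $V\in L^1$. In both works $C_t$ is doubly exponential in $t$. Chong, Lee and Sun [7] found a time independent rate for squeezed coherent states and $V\in L^3$. They approach hard cores, with a weaker rate, through a coupling of order $\log N$.

The closest earlier statement on true hard cores is in a preprint of Pickl [8]. It asserts convergence, without a rate, for compactly supported potentials, uniformly in time if $\varphi_t$ decays. It assumes that the initial depletion and the excess energy per particle vanish like a power of $N$.

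We prove two results. Theorem 1 gives uniform convergence with no assumption on the range of $V$, on the decay of $\varphi_t$, or on the excess energy beyond boundedness. Theorem 2 gives the optimal rate, with a time independent constant and no integrability assumption on $V$.

The model is the following. Let $V:\mathbb R^3\to[0,\infty]$ be measurable, radial, not almost everywhere zero, and integrable outside some ball. Its scattering length is defined by $8\pi a=\inf\int(2|\nabla u|^2+V|u|^2)$, with $u\to1$ at infinity. The Hamiltonian is
$$H_N=\sum_{j=1}^N-\Delta_j+\sum_{i<j}V_N(x_i-x_j),\qquad V_N(x)=N^2V(Nx). \tag{2}$$
It is defined by its quadratic form $H_N[\cdot,\cdot]$ and acts on the closure of the symmetric functions of finite energy. Let $\psi_t=e^{-itH_N}\psi_0$ be normalized, with one particle density $\gamma_t$. Let $\varphi_t$ solve (1) with initial value $\varphi_0$. The depletion is $\alpha_t=1-\langle\varphi_t,\gamma_t\varphi_t\rangle$, and $\operatorname{Tr}\big|\gamma_t-|\varphi_t\rangle\langle\varphi_t|\big|\le2\alpha_t^{1/2}$.

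**Theorem 1.** *Let $\varphi_0\in H^1(\mathbb R^3)$. If $H_N[\psi_0]\le CN$ and $\alpha_0\to0$, then*
$$\lim_{N\to\infty}\ \sup_{t\in\mathbb R}\ \operatorname{Tr}\big|\gamma_t-|\varphi_t\rangle\langle\varphi_t|\big|=0. \tag{3}$$

For the rate we use the excess energy introduced in [5, 6]. Put $\kappa=8\pi a$, $p=|\varphi_t\rangle\langle\varphi_t|$, $q=1-p$, $h=-\Delta+\kappa|\varphi_t|^2$ and $v=q\gamma_t\varphi_t$. Then
$$\mathcal E_t=N^{-1}H_N[\psi_t]-E-2\operatorname{Re}\langle h\varphi_t,v\rangle,\qquad E=\|\nabla\varphi_t\|_2^2+\tfrac\kappa2\|\varphi_t\|_4^4. \tag{4}$$

**Theorem 2.** *Let $V$ have compact support and let $\varphi_0$ be a Schwartz function. There is $C=C(V,\varphi_0)$ such that, for all $N$, all solutions of finite energy and all $s,t\in\mathbb R$,*
$$\alpha_t+|\mathcal E_t|\le C\big(\alpha_s+|\mathcal E_s|+N^{-1}\big). \tag{5}$$
*If $\alpha_0+|\mathcal E_0|=O(N^{-1})$, then also $\liminf_N N\alpha_t>0$ for every $t$.*

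Three consequences are proved in part (v). In (b), (c) and (6), $V$ and $\varphi_0$ are as in Theorem 2.

(a) Let $\psi_0$ be the ground state in a confining trap $V_{\rm ext}\ge0$, and $\varphi_0$ the GP minimizer. The hypotheses of Theorem 1 hold by [9], also for hard spheres. If $e_N$ is the trapped energy per particle minus the GP minimum, then
$$\sup_t\alpha_t\le C\big(\alpha_0+|e_N|+N^{-1}\big). \tag{6}$$
For a harmonic trap and $V\in L^3$ one has $\alpha_0+|e_N|=O(N^{-1})$ by [10]. Thus the main theorem of [1] holds there with $\sup_t\alpha_t\le C/N$.

(b) For every $V$ and $\varphi_0$ there are states with $\alpha_0+|\mathcal E_0|=O(N^{-1})$.

(c) For $\psi_0=\varphi_0^{\otimes N}$ one has $\sup_t\alpha_t\le CN^{-1/2}$. If there is a hard core, $\psi_0$ is first projected onto the Hilbert space and normalized. A rate for product states was asked for in [4].

*Outline of the proof.* Part (i) extracts the short scale structure from the energy by completing a square, an idea used in [11, 6]. We arrange the square so that $\int V$ never appears. In part (ii) we multiply the observables by a factor of range $O(1/N)$. This replaces $V$ by a smooth pseudopotential, up to errors of order $1/N$. Part (iii) is a Gronwall argument. The projections $p,q$ and the pair correction used there come from [3, 5, 6], and dispersion is used as in [7, 8]. Part (iv) follows the hierarchy strategy of [1].

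Until part (iv), $V$ vanishes for $|x|>R$. We write $\varepsilon=1/N$ and $\delta=\alpha+\varepsilon$, and we drop the index $t$. Subscripts indicate particles, so $V_{ij}=V_N(x_i-x_j)$ and $\alpha=\|q_1\psi\|^2$. For $G\in L^2(\mathbb R^{3m})$ let
$$b(G)\psi=\int\overline G\,\psi\,dx_1\cdots dx_m,\qquad \phi_m=b(\varphi^{\otimes m})\psi .$$
We need four preliminary facts.

*The scattering solution.* The minimizer $f$ for $V_N$ is radial, and [12, App. C]
$$0\le f\le1,\quad f=1-\frac{\varepsilon a}{|x|}\ \ (|x|\ge R\varepsilon),\quad N|\nabla f|\le\frac a{|x|^2},\quad N\!\int(2|\nabla f|^2+V_Nf^2)=\kappa. \tag{7}$$
Moreover, $N\Delta f$ is a positive measure of mass $\kappa/2$ on $|x|\le R\varepsilon$. The scattering equation reads $\int(2\nabla f\cdot\nabla\xi+V_Nf\xi)=0$ for $\xi\in H^1$ of finite energy.

*Close particles.* Let $1_{ij}$ be the indicator of $|x_i-x_j|\le16R\varepsilon$. Fix $m_0\ge2$. Let $J_{ij}$ be the indicator that at most $m_0$ particles $l\ne i,j$ lie within $64R\varepsilon$ of $x_j$. Then $\sum_j1_{1j}J_{1j}\le m_0+1$. Since $V\neq0$, the Neumann problem on a large ball has positive ground state energy. By scaling,
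$$\int1_{12}|\xi|^2dx_1\le C\varepsilon^2\int1_{12}\big(|\nabla_1\xi|^2+V_{12}|\xi|^2\big)dx_1, \tag{8}$$
and likewise for any larger radius $O(\varepsilon)$. Define
$$\nu^2=\varepsilon+\int1_{12}\big(|\nabla_1\psi|^2+V_{12}|\psi|^2\big).$$
If $H_N[\psi]\le CN$, then $\nu\le C$ and
$$\|1_{12}\psi\|\le C\varepsilon\nu,\qquad \int_{\min_{j\ge2}|x_1-x_j|\le64R\varepsilon}|\psi|^2\le C\varepsilon^2,\qquad \int1_{12}J_{12}|\psi|^2\le C\varepsilon^3. \tag{9}$$
The second bound is a form of Dyson's lemma [13]. To prove it, choose a maximal $64R\varepsilon$-separated subset of $\{x_2,\dots,x_N\}$ and apply (8) on the balls of twice that radius, which have bounded overlap. The third bound follows from the second by symmetry.

*Linearization.* If $\xi$ is symmetric in $n$ variables and $g\perp\varphi$, then
$$\Big\|\frac1n\sum_j|g\rangle\langle\varphi|_j\,\xi\Big\|^2\le\|g\|^2\Big(\|q_1\xi\|^2+\frac1n\|\xi\|^2\Big). \tag{10}$$
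To see this, expand the square and commute the two operators in each off-diagonal term.

Let $T$ be bounded on $L^2(\mathbb R^{3m})$, with symbol $P(u)=\langle u^{\otimes m},Tu^{\otimes m}\rangle$. Let $\operatorname{Lin}P$ be the first order Taylor polynomial of $z\mapsto P(\varphi+z)$, $z\perp\varphi$, evaluated at $z=v$. Then
$$\langle\psi,T\psi\rangle=\operatorname{Lin}P+O(\|T\|\delta). \tag{11}$$
Indeed, insert $1=p_j+q_j$ on both sides of $T$. Terms with a $q$ on each side are $O(\|T\|\alpha)$. Terms with at most one $q$ in total give $\operatorname{Lin}P+O(\|T\|\alpha)$. The others have, up to relabeling and conjugation, the form $\langle G\phi_m,q_1\psi\rangle$ with $G=q_1q_2G$. Averaging particle 2 over $\{2,m+1,\dots,N\}$ and using (10) bounds them by $C\|G\|\delta$.

*Decay.* Solutions of (1) in $H^1$ are global, scatter, and lie in $L^2_tW^{1,6}_x\subset L^2_tL^\infty_x$ [14]. Let $\varphi_0$ be Schwartz. The inequality $\||u|^2u\|_{H^n}\le C\|u\|_\infty^2\|u\|_{H^n}$ and Gronwall's lemma bound every $H^n$ norm uniformly in time.

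The operator $x+2it\nabla=e^{ix^2/4t}\,2it\nabla\,e^{-ix^2/4t}$ commutes with $i\partial_t+\Delta$. The same argument therefore bounds $t^2\|\nabla^2(e^{-ix^2/4t}\varphi_t)\|_2$. Agmon's inequality gives $\|\varphi_t\|_\infty\le C|t|^{-3/2}$, and interpolation with $H^n$ gives
$$\omega(t):=\|\varphi_t\|_{W^{4,\infty}}\le C(1+|t|)^{-5/4}. \tag{12}$$
For $g\in\{\varphi,h\varphi\}$ put $S=\frac12(g\otimes\varphi+\varphi\otimes g)$. Since $(\nabla_1-\nabla_2)S$ vanishes on the diagonal, $\int|(\nabla_1-\nabla_2)S(x+z,x)|^2dx\le C\omega^2\min(1,|z|^2)$. Hence
$$\big\||x_1-x_2|^{-2}(\nabla_1-\nabla_2)S\big\|_2\le C\omega. \tag{13}$$

*(i) The short scale structure.* Set $\mathbf a_j=q_j\nabla f(x_1-x_j)p_j$ and
$$\mathbf F=\nabla\varphi(x_1)\phi_1+\varphi(x_1)\sum_{j\ge2}\mathbf a_j\phi_1,\qquad \Omega_{1j}=f_{1j}p_1p_j\psi,\qquad \Upsilon_{1j}=\psi-\Omega_{1j},$$
$$\mathcal Q=\|\nabla_1\psi-\mathbf F\|^2+\frac{N-1}2\int V_{12}|\Upsilon_{12}|^2,\qquad D=\mathcal Q+\delta .$$

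**Theorem 3.** *For every normalized symmetric $\psi$ of finite energy, uniformly in $t$,*
$$\mathcal E=\mathcal Q+O(\delta), \tag{14}$$
$$\varepsilon^{-3}\int1_{12}J_{12}|\Upsilon_{12}|^2+\nu^2\le CD. \tag{15}$$

*Proof.* We expand the squares in $\mathcal Q$. With $\mathbf m=N\nabla f*|\varphi|^2$ we have $\varphi(x_1)\mathbf a_j\phi_1=(\nabla f_{1j}-\varepsilon\mathbf m(x_1))p_1p_j\psi$. The scattering equation in $x_1$ gives
$$\langle\nabla f_{12}\,p_1p_2\psi,\nabla_1\psi\rangle+\tfrac12\langle\Omega_{12},V_{12}\psi\rangle=-\langle\nabla f_{12}\cdot\nabla_1p_1p_2\psi,\psi\rangle .$$
On the right, symmetry allows us to replace $\nabla_1$ by $\frac12(\nabla_1-\nabla_2)$. By (13), $N$ times this term is the expectation of a bounded operator.

Next consider $\|\varphi(x_1)\sum_j\mathbf a_j\phi_1\|^2$. Since $|x|^{-2}\in L^1+L^2$, Young's inequality gives
$$\|\varphi(x_1)N\mathbf a_2^*\phi_1\|\le C\alpha^{1/2}. \tag{16}$$
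Commuting $\mathbf a_j^*$ with $\mathbf a_l$ shows that the off-diagonal terms sum to $O(\alpha)$. The diagonal terms, together with $\frac{N-1}2\int V_{12}|\Omega_{12}|^2$, give $\frac\kappa2\|\varphi\|_4^4\|\phi_2\|^2+O(\varepsilon)$. This is because the even measure $N(2|\nabla f|^2+V_Nf^2)dx$ has mass $\kappa$ and integrates $\min(1,|x|^2)$ to $O(\varepsilon)$.

Let $\mu(y)=N\int(\varphi\nabla\bar\varphi)(x)\cdot\nabla f(x-y)dx$. Up to $O(\delta)$, we have found that $N^{-1}H_N[\psi]-\mathcal Q$ equals
$$2\operatorname{Re}\langle\nabla_1p_1\psi-\mathbf m(x_1)p_1p_2\psi,\nabla_1\psi\rangle-2\operatorname{Re}\langle N\nabla f_{12}\cdot\nabla_1p_1p_2\psi,\psi\rangle-2\operatorname{Re}\langle\phi_1,q_2\mu(x_2)p_2\phi_1\rangle-E .$$
All three operators are bounded, so (11) applies and yields
$$2\operatorname{Re}\Big[\langle\nabla\varphi,\nabla(\varphi+v)\rangle-\int\mathbf m\cdot\nabla\big(\bar\varphi(\varphi+v)\big)-\int(\mu+\bar\mu)\bar\varphi v\Big]-E .$$
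Now $-(\mu+\bar\mu)=\operatorname{div}\mathbf m=\frac\kappa2|\varphi|^2+O(\varepsilon)$ in $L^\infty$. The last expression is therefore $E+2\operatorname{Re}\langle h\varphi,v\rangle+O(\varepsilon)$, which proves (14).

For (15), write $\nabla_1\Upsilon_{12}=(\nabla_1\psi-\mathbf F)+\mathbf R$, where
$$\mathbf R=\nabla\varphi(x_1)(\phi_1-f_{12}p_2\phi_1)-\varepsilon\mathbf m(x_1)p_1p_2\psi+\varphi(x_1)\sum_{j\ge3}\mathbf a_j\phi_1 .$$
We apply (10) at fixed $x_1,x_2$, using $\|\nabla f\|_2^2\le C\varepsilon$, and then integrate $x_1$ over the ball around $x_2$. This gives $\int1_{12}|\mathbf R|^2\le C\varepsilon^3N\delta$. By symmetry and bounded overlap, $N\int1_{12}J_{12}|\nabla_1\psi-\mathbf F|^2\le C\mathcal Q$. Now (8) gives the first bound in (15). The second follows from $\psi=\Upsilon_{12}+\Omega_{12}$ and $\int1_{12}(|\nabla_1\Omega_{12}|^2+V_{12}|\Omega_{12}|^2)\le C\varepsilon$. ∎

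*(ii) Removing the singular potential.* Fix a smooth radial $0\le\chi\le1$, equal to $1$ on $|x|\le1$ and to $0$ on $|x|\ge2$. For $r\ge R\varepsilon$ define
$$k^r=\big(1-\chi(x/r)\big)\frac a{|x|},\qquad W^r=-2\Delta k^r,\qquad \theta^r=f+\varepsilon k^r=1-\chi(x/r)(1-f).$$
The function $W^r$ is smooth, supported in $r\le|x|\le2r$, and bounded by $Cr^{-3}$. Since $V_Nk^r=0$ and $\int W^r/|x|=8\pi k^r(0)=0$, we have
$$(-2\Delta+V_N)\theta^r=\varepsilon W^r\ \ \text{weakly},\qquad \int W^r=\int W^rf=\kappa. \tag{17}$$

Let $m\le m_0$. We take $\theta=\theta^r$ and $W=W^r$ with $r=R\varepsilon$; for $m=1$ we also allow $r=8R\varepsilon$. Note that $\int(|\nabla\theta|^2+V_N\theta^2)\le C\varepsilon$. A *test function* is a smooth $G\in H^2(\mathbb R^{3m})$ that vanishes whenever two of its arguments are within $4R\varepsilon$. We enforce this with the cutoff $\sigma(x)=1-\chi(x/(4R\varepsilon))$.

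Let $\|G\|_*^2$ be the supremum, over $i$ and $x_i$, of the integral of $|G|^2$ in the other variables. Let $[G]^2$ be $\|G\|_*^2$ plus the supremum, over $i\ne i'$ and $x_i,x_{i'}$, of $\min(1,|x_i-x_{i'}|^2)$ times the integral of $|G|^2$ in the other $m-2$ variables. For $m=1$, both norms are $\|G\|_\infty$. Define
$$\Theta=\prod_{i\le m<j}\theta_{ij},\qquad B(G)\psi=b(G)(\Theta\psi).$$

Assume $H_N[\psi]\le CN$. Let $I$ be the indicator that $x_{m+1}$ is farther than $64R\varepsilon$ from $x_{m+2},\dots,x_N$, so that $I\le J_{i,m+1}$ for $i\le m$. By (9), $\|(1-\Theta)\psi\|\le C\varepsilon$. If $\|G'\|_2+\|G'\|_*\le C$, then $\eta=B(G')\psi$ has finite energy and
$$\|\eta-b(G')\psi\|\le C\varepsilon,\qquad \|(1-I)\eta\|\le C\varepsilon,\qquad \|\nabla_{m+1}\eta\|\le C. \tag{18}$$
For any $\eta(x_{m+1},\dots,x_N)$ and any function $|X|\le1$, Cauchy–Schwarz and (9) give
$$|\langle W_{i,m+1}J_{i,m+1}G\eta,\psi\rangle|\le C\|G\|_*\|\eta\|,\qquad |\langle W_{i,m+1}XG\eta,\psi\rangle|\le CN^{1/2}\nu\|G\|_*\|\eta\|. \tag{19}$$
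Consequently, changing $\eta$ by $O(\varepsilon)$ costs $O(\|G\|_*\varepsilon^{1/2}\nu)$. So does inserting or deleting $J$, provided that $\|(1-I)\eta\|\le C\varepsilon$.

**Theorem 4.** *Let $G,G'$ be test functions and $\eta=B(G')\psi$ as above. Then*
$$H_N[G\Theta\eta,\psi]-H_{N-m}[\eta,B(G)\psi]=\langle(-\Delta G)\Theta\eta,\psi\rangle+\sum_{i\le m}\langle W_{i,m+1}G\eta,\psi\rangle+O\big([G]\varepsilon^{1/2}\nu+\mathcal X\big), \tag{20}$$
*where*
$$\mathcal X=N\sum_{i\le m}\int|\nabla\theta_{i,m+1}||\nabla_iG||\eta||\psi|\le C\|\nabla G\|_*\varepsilon^{1/2}\nu .$$

*Proof.* Let $\Theta^{ij}$ be $\Theta$ without the factor $\theta_{ij}$. By the Leibniz rule, the left side of (20) is $\sum_i\langle\Theta\eta\nabla_iG,\nabla_i\psi\rangle$ plus the sum over $i\le m<j$ of
$$\langle G\eta\Theta^{ij}\nabla\theta_{ij},(\nabla_i-\nabla_j)\psi\rangle+\langle G\eta\Theta^{ij}\theta_{ij},V_{ij}\psi\rangle+\langle G\Theta^{ij}\nabla\theta_{ij}\cdot\nabla_j\eta,\psi\rangle. \tag{21}$$
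The first sum equals $\langle(-\Delta G)\Theta\eta,\psi\rangle+O(\mathcal X)$. By symmetry, each $j$ contributes as much as $j=m+1$, which we now fix. The last terms in (21) sum to at most
$$CN\|G\|_*\|\nabla\theta\|_2\|\nabla_j\eta\|\,\|1_{ij}\psi\|\le C\|G\|_*\varepsilon^{1/2}\nu .$$
The bound on $\mathcal X$ is obtained in the same way.

In the first two terms of (21), we replace $\Theta^{ij}$ by $\tilde\Theta=\prod_{i'\ne i,\,l\ne j}\theta_{i'l}$. On the support of the integrands these functions agree unless $I=0$. The total error is thus at most $CN\|G\|_*\varepsilon^{1/2}\|(1-I)\eta\|\,\nu\le C\|G\|_*\varepsilon^{1/2}\nu$.

Since $\tilde\Theta$ does not depend on $x_i,x_j$, (17) turns the two terms into
$$\varepsilon\langle W_{ij}G\tilde\Theta\eta,\psi\rangle-\langle\tilde\Theta\nabla\theta_{ij}\cdot(\eta\nabla_iG-G\nabla_j\eta),\psi\rangle .$$
The second bracket is estimated as above. It remains to delete $\tilde\Theta$ from the first. The region $I=0$ is controlled by (19). Where $I=1$ and $W_{ij}\neq0$, the integral of $|G|^2(1-\tilde\Theta)$ over the $x_{i'}$, $i'\ne i$, is at most
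$$C[G]^2\varepsilon^3\sum_{l>m+1}\big(1+|x_j-x_l|^{-2}\big).$$
By Hardy's inequality and (18), its expectation in $\eta$ is $O([G]^2\varepsilon^2)$. The error is therefore at most $CN^{3/2}[G]\varepsilon\|1_{ij}\psi\|\le C[G]\varepsilon^{1/2}\nu$. Finally, replacing $(N-m)\varepsilon$ by $1$ costs $O([G]\varepsilon)$, by (19). ∎

For time dependent test functions put $\mathcal S=-\Delta-i\partial_t$. Let $\mathcal T(\eta,G)$ be the left side of (20) minus $\langle i\dot G\Theta\eta,\psi\rangle$. Thus $\mathcal T$ is given by (20) with $-\Delta G$ replaced by $\mathcal SG$. The terms containing $H_{N-m}$ cancel in the identity
$$i\frac d{dt}\langle B(G')\psi,B(G)\psi\rangle=\mathcal T(B(G')\psi,G)-\overline{\mathcal T(B(G)\psi,G')}. \tag{22}$$
We differentiate only for $\psi$ in the operator domain. The integrated estimates extend to all states of finite energy by density.

*(iii) The optimal rate.* Since $\alpha_t\le1$ and $|\mathcal E_t-\mathcal E_s|\le C$, it suffices to prove (5) for large $N$ and $H_N[\psi]\le CN$. We write $\simeq$ for equality up to $O(\omega D)$. By (15), $\omega\varepsilon^{1/2}\nu\simeq0$. Also by (15), for $W=W^{R\varepsilon}$ or $W^{8R\varepsilon}$ and any $\Xi$,
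$$\langle W_{1j}J_{1j}\Xi,\psi\rangle=\langle W_{1j}J_{1j}\Xi,\Omega_{1j}\rangle+O\big(D^{1/2}\||W_{1j}|^{1/2}\Xi\|\big). \tag{23}$$
If $\Xi=G\eta$ with $j=m+1$ and $\|(1-I)\eta\|\le C\varepsilon$, then deleting $J$ on the right costs $O(\|G\|_*\varepsilon)$.

Let $g\in\{\varphi,h\varphi\}$, so that $\|g\|_{W^{2,\infty}}+\|\mathcal Sg\|_2\le C\omega$. From now on in this part, $W=W^{8R\varepsilon}$ and $W'=W^{R\varepsilon}$. Fix a small $\ell>0$, and with $S$ as in (13) put
$$k=k^{8R\varepsilon}-k^\ell,\qquad K=k_{12}S,\qquad G^\circ=q_1q_2K,\qquad G=\sigma_{12}G^\circ,\qquad G_0=\sigma_{12}\,\varphi\otimes\varphi,$$
$$\Lambda_g=\langle B(G_0)\psi,B(G)\psi\rangle,\qquad Y_g=\langle W_{12}(g\otimes\varphi)\phi_2,\psi\rangle .$$

*Step 1.* We claim that
$$Y_g\simeq i\dot\Lambda_g+\kappa\langle g,|\varphi|^2(\varphi+2v)\rangle. \tag{24}$$
We have $K-G^\circ=K_1\otimes\varphi+\varphi\otimes K_1-\langle\varphi,K_1\rangle\varphi\otimes\varphi$, where $2K_1=g\,(k*|\varphi|^2)+\varphi\,(k*(g\bar\varphi))$. Since $\|k\|_1\le C$, we get $\|K_1\|_{H^2}+\|K_1\|_{W^{1,\infty}}+\|\dot K_1\|_2\le C\omega$. Together with $-2\Delta k=W-W^\ell$ and (13), this gives
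$$[G]+[G_0]\le C\omega,\qquad \mathcal SG^\circ=W_{12}S+K',\qquad \|K'\|_2\le C\omega .$$

The function $k$ vanishes wherever $\sigma\ne1$. The terms of $\mathcal SG$ and $\mathcal SG_0$ in which a derivative falls on $\sigma$ thus have $L^2$ norm $O(\omega\varepsilon^{-1/2})$. They are supported in $1_{12}=1$, so they contribute $O(\omega\varepsilon^{1/2}\nu)$. Furthermore,
$$\|(1-\sigma_{12})G^\circ\|_*+\|(1-\sigma_{12})G^\circ\|_2\le C\omega\varepsilon^{3/2},$$
and likewise for $\varphi\otimes\varphi$.

Next we check that $\mathcal X\simeq0$. The only part of $\nabla G$ or $\nabla G_0$ whose $\|\cdot\|_*$ norm exceeds $C\omega$ is $S\nabla k$. We must therefore bound $N\int|\nabla\theta_{13}||\nabla k_{12}||\eta||\psi|$ by $CD$. Split
$$\psi=(1-J_{13})\psi+J_{13}\Upsilon_{13}+J_{13}\Omega_{13}.$$
Since $\|\nabla\theta\|_2\|\nabla k\|_2\le C$, the first two parts give $O(\varepsilon\nu)$ and $O(\varepsilon^{1/2}D^{1/2})$. For the third we use $\|\nabla\theta\|_1\le C\varepsilon^2$, $\|\nabla k\|_{6/5}\le C$ and the Sobolev inequality in $x_2$. This gives $O(\varepsilon)$.

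Deleting $\Theta$ next to $W_{12}S$ costs at most $C\omega N^{3/2}\varepsilon\|1_{12}\psi\|$, because it changes the integrand only when $x_1$ lies in a set of volume $O(\varepsilon^2)$. Replacing $B(G_0)\psi$ by $\phi_2$ in that term obeys the same bound. Theorem 4, (18) and (19) now yield
$$\mathcal T(B(G_0)\psi,G)\simeq Y_g+\langle K'\phi_2,\psi\rangle+2\langle W'_{13}J_{13}G^\circ\phi_2,\psi\rangle. \tag{25}$$

In the last term, $J_{13}\psi$ and $J_{13}\Omega_{13}$ are symmetric in $x_2,x_4,\dots,x_N$. We may therefore apply (23) with $\Xi$ the average of $G^\circ\phi_2$ over these variables. By (10), $\||W'_{13}|^{1/2}\Xi\|\le C\omega\delta^{1/2}$. Undoing the average and using (11) and (17), we find
$$\langle W'_{13}J_{13}G^\circ\phi_2,\psi\rangle\simeq\langle W'_{13}G^\circ\phi_2,\Omega_{13}\rangle\simeq\kappa\langle G^\circ,|\varphi|^2\varphi\otimes v\rangle .$$
Again by (11),
$$\langle K'\phi_2,\psi\rangle\simeq\langle\mathcal SG^\circ-W_{12}S,\ \varphi\otimes(\varphi+2v)\rangle .$$
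Differentiating the identity $p_1G^\circ=0$ gives $\langle\mathcal SG^\circ,\varphi\otimes y\rangle=-\kappa\langle G^\circ,|\varphi|^2\varphi\otimes y\rangle$ for every $y$. This vanishes for $y=\varphi$, and for $y=2v$ it cancels the last term of (25). Since $\int W=\kappa$, the right side of (25) is $\simeq Y_g-\kappa\langle g,|\varphi|^2(\varphi+2v)\rangle$.

In the other term of (22), $\mathcal T(B(G)\psi,G_0)$, we replace $B(G)\psi$ by $\eta=b(G^\circ)\psi$, which has norm $O(\delta^{1/2})$. By (23),
$$\mathcal T(B(G)\psi,G_0)\simeq\langle\mathcal S(\varphi\otimes\varphi)\eta,\psi\rangle+2\langle W'_{13}(\varphi\otimes\varphi)\eta,\Omega_{13}\rangle .$$
These are expectations of operators of norm $O(\omega)$. Their symbols contain the factor $\overline{\langle G^\circ,u\otimes u\rangle}$, which is of second order at $u=\varphi$. By (11) they are $\simeq0$, and (24) follows.

*Step 2.* We now use $m=1$ and $r=8R\varepsilon$. Let $g,g'\in\{\varphi,h\varphi\}$, and note that $c_g=\langle g,\varphi\rangle$ is real. Write $b(g')\psi=c_{g'}\varphi(x_2)\phi_2+\eta^\perp$, where $\|\eta^\perp\|\le C\delta^{1/2}$. Both summands satisfy $\|(1-I)\,\cdot\,\|\le C\varepsilon$. Theorem 4 and (23) give
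$$\mathcal T(B(g')\psi,g)\simeq\langle(\mathcal Sg)\,b(g')\psi,\psi\rangle+c_{g'}Y_g+\langle W_{12}\,g\,\eta^\perp,\Omega_{12}\rangle .$$
By (11) and (17), the last term is $\simeq\kappa\overline{\langle g',v\rangle}\langle g,|\varphi|^2\varphi\rangle+\kappa c_{g'}\langle g,\varphi^2\bar v\rangle$. Inserting (24), we obtain
$$\mathcal T(B(g')\psi,g)\simeq ic_{g'}\dot\Lambda_g+\operatorname{Lin}\big[\overline{\langle g',u\rangle}\,\mathcal I_g(u)\big],\qquad \mathcal I_g(u)=\langle\mathcal Sg,u\rangle+\kappa\langle g,|u|^2u\rangle .$$
For both choices of $g$ one has $\mathcal Sg=-\kappa(2|\varphi|^2g-\varphi^2\bar g)$. For $g=h\varphi=i\dot\varphi$ this follows by differentiating (1). Hence
$$\operatorname{Lin}\mathcal I_g=i\dot c_g+2\kappa\operatorname{Re}\int\bar\varphi^2g\,v,\qquad \dot c_\varphi=0,\qquad |\dot c_g|\le C\omega .$$
The part linear in $v$ is real, so it drops out of the real part of (22):
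$$\frac d{dt}\operatorname{Re}\langle B(\varphi)\psi,B(g)\psi\rangle\simeq\dot c_g+\operatorname{Re}\big(\dot\Lambda_g+c_g\dot\Lambda_\varphi\big).$$
By (11), $|\Lambda_g|\le C_0\ell^{1/2}\delta+C\varepsilon$, with $C_0$ independent of $\ell$. Therefore
$$\mathcal F_g=c_g-\operatorname{Re}\langle B(\varphi)\psi,B(g)\psi\rangle+\operatorname{Re}(\Lambda_g+c_g\Lambda_\varphi)\qquad\text{satisfies}\qquad|\dot{\mathcal F}_g|\le C\omega D .$$

*Step 3.* For small $\ell$ we have $\frac12\alpha-C\varepsilon\le\mathcal F_\varphi\le C\delta$. Also $\mathcal F_{h\varphi}=-\operatorname{Re}\langle h\varphi,v\rangle+O(\delta)$. By (14), for suitable large $\lambda$ and $\lambda'$, the quantity
$$\mathcal G=N^{-1}H_N[\psi]-E+2\mathcal F_{h\varphi}+\lambda\mathcal F_\varphi+\lambda'\varepsilon$$
is comparable to $D$, and $D$ is comparable to $\alpha+|\mathcal E|+\varepsilon$. Both energies are conserved, so $|\dot{\mathcal G}|\le C\omega\mathcal G$. Since $\omega$ is integrable by (12), this proves (5).

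*Step 4.* For the lower bound, fix $t$ and suppose $D\le C\varepsilon$. Let $\mathbf G=q_2\mathbf G\in H^1(\mathbb R^6;\mathbb C^3)$ have $L^2$ norm one. We pair $\mathbf G\phi_2$ with the identity
$$\varphi(x_1)\sum_j\mathbf a_j\phi_1=\nabla_1q_1\psi-(\nabla_1\psi-\mathbf F).$$
Average over $x_2,\dots,x_N$ and use (10). The right side then contributes at most $C_{\mathbf G}(\varepsilon\alpha)^{1/2}+C\varepsilon$. On the left, the terms $j\ge3$ sum to $O(\alpha)$ by (16), and $j=2$ gives $\langle\mathbf G,\nabla f_{12}\,\varphi\otimes\varphi\rangle\|\phi_2\|^2$. Hence
$$\Big|\Big\langle\mathbf G,\ a\frac{x_1-x_2}{|x_1-x_2|^3}\,\varphi\otimes\varphi\Big\rangle\Big|\le C+C_{\mathbf G}\liminf_N(N\alpha)^{1/2},$$
with $C$ independent of $\mathbf G$. The function in the bracket is not square integrable, while its $p_2$ component is. The left side can thus be made larger than $C$. This completes the proof of Theorem 2. ∎

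*(iv) General initial states.* We now prove Theorem 1. By complex conjugation it suffices to consider $t\ge0$.

For large $R$ we construct $f$, $\theta$ and $W=W^{R\varepsilon}$ from the truncated potential $V1_{|x|\le R}$. Its scattering length $a_R$ satisfies $0\le8\pi(a-a_R)\le\tau:=\int_{|x|>R}V$.

Let $G^\circ$ and $G'^\circ$ be tensor products of $m$ freely evolving Schwartz functions. Put $G=G^\circ\prod_{i<i'}\sigma_{ii'}$ and $\eta=B(G)\psi$, and define $G',\eta'$ in the same way. As before, derivatives of $\sigma$ contribute $O(\varepsilon^{1/2})$.

Since $\int V_{12}|\psi|^2\le C\varepsilon$, Cauchy–Schwarz shows that the tail of $V$ adds $O(\tau^{1/2}\|G\|_*)$ to (20), with a constant independent of $R$. For $m\ge2$ it also adds a term $o(1)$ from pairs $i,i'\le m$. So, locally uniformly in $t$,
$$i\frac d{dt}\langle\eta',\eta\rangle=\sum_{i\le m}\Big(\langle W_{i,m+1}G\eta',\psi\rangle-\overline{\langle W_{i,m+1}G'\eta,\psi\rangle}\Big)+O(\tau^{1/2})+o(1). \tag{26}$$
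By (19) the right side is bounded uniformly in $N$. For $m=1$ and $g_t=e^{it\Delta}g$, every term carries a factor $\|g_t\|_{W^{1,\infty}}$. Thus, for all $t$ and large $N$,
$$\Big|\frac d{dt}\|B(g_t)\psi_t\|^2\Big|\le C_g(1+|t|)^{-3/2}. \tag{27}$$

*Energy cutoff.* Approximating $\varphi_0$ by $g$ in (27), we see that $\|q_1e^{isH_N/N}\psi_0\|\to0$ for each fixed $s$. By Fourier inversion, $\|q_1\beta(H_N/N)\psi_0\|\to0$ for $\beta\in C_c^\infty$. For a suitable $\beta$ supported in $(-M,M)$, the vector $\beta(H_N/N)\psi_0$ is within $CM^{-1/2}$ of $\psi_0$. Since $\alpha_t^{1/2}$ is Lipschitz in $\psi_0$, we may assume that $\psi_0$ lies in the spectral subspace $\{H_N\le MN\}$.

*A priori bound.* Let $A=\sum_{n\le n_0}|g_n\rangle\langle g_n|\le1-\Delta$, where $g_n=(1-\Delta)^{1/2}e_n$ and the $e_n$ are the Hermite functions. Let $d_m$ be the limit superior in $N$ of the supremum of $\langle\psi,A^{\otimes m}\psi\rangle$ over unit vectors in that subspace. Summing over all products $G^\circ$ of $m$ of the $g_n$, we get
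$$\langle\psi,A^{\otimes(m+1)}\psi\rangle\le\sum_{G^\circ}\Big(\|\eta\|^2+\frac{H_{N-m}[\eta]}{N-m}\Big)+o(1).$$
By (20), $H_{N-m}[\eta]=\langle\eta,B(G)H_N\psi\rangle+O(1)$. The vector $H_N\psi/N$ lies in the same subspace and has norm at most $M$. Cauchy–Schwarz then gives $d_{m+1}\le(1+M)d_m$, so $d_m\le(1+M)^m$ for every $n_0$.

*The hierarchy.* By (26) and Arzelà–Ascoli, every subsequence has a further subsequence along which all marginals converge weak\*, locally uniformly in $t$. By the weak quantum de Finetti theorem [15], the limits are $\gamma_t^{(m)}=\int|u\rangle\langle u|^{\otimes m}d\mu_t(u)$, with $\mu_t$ a probability measure on the unit ball of $L^2$. The a priori bound shows that $\|u\|_{H^1}^2\le1+M$ almost surely.

For fixed $\ell$, write $W-W^\ell=\operatorname{div}\mathbf j$, where $|\mathbf j|\le C|x|^{-2}1_{R\varepsilon\le|x|\le2\ell}$. In (26), average particle $m+1$ over all $j>m$ and integrate by parts in $x_i$. We have
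$$\int\Big|\frac1{N-m}\sum_j\mathbf j(x-x_j)\Big|^2dx\le\frac CR+\frac C{N^2}\sum_{j\ne l}\frac{\ell}{|x_j-x_l|^2}.$$
By Hardy's inequality, replacing $W$ by $W^\ell$ in (26) therefore costs $O((R^{-1}+\ell)^{1/2})+o(1)$.

The operator $|G'^\circ\rangle\langle G^\circ|W^\ell_{i,m+1}(1-\Delta_{m+1})^{-1/2}$ is compact, and the kinetic energy is bounded. We can thus let $N\to\infty$ in the time integral of (26), then $R\to\infty$, and finally $\ell\to0$. In the last step, $(W^\ell*|u|^2)u\to\kappa|u|^2u$ in $L^2$, and dominated convergence applies. The result is the integral form of
$$i\partial_t\gamma^{(m)}=\sum_{i\le m}[-\Delta_i,\gamma^{(m)}]+\kappa\sum_{i\le m}\operatorname{Tr}_{m+1}[\delta_0(x_i-x_{m+1}),\gamma^{(m+1)}],$$
where $\delta_0$ is the Dirac measure.

By [16], solutions of this hierarchy that are weak\* limits of bosonic marginals and satisfy $\operatorname{Tr}\prod_i(1-\Delta_i)\gamma_t^{(m)}\le C^m$ are determined by their initial values. Hence $\gamma^{(m)}_t=|\varphi_t\rangle\langle\varphi_t|^{\otimes m}$, and $\alpha_t\to0$ uniformly on bounded intervals.

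*Large times.* Let $\zeta>0$. Since $\varphi_t$ scatters, there are a normalized Schwartz function $g$ and a time $T$ with $\|\varphi_t-g_t\|_2\le\zeta$ for $t\ge T$. Enlarging $T$, we may assume that the right side of (27) has integral at most $\zeta$ over $[T,\infty)$. Then $\sup_{t\ge T}\alpha_t\le\alpha_T+5\zeta+o(1)$, which proves (3). ∎

*(v) Examples of initial states.* For (a), the Euler–Lagrange equation gives $qh\varphi_0=-qV_{\rm ext}\varphi_0$. Hence
$$\mathcal E_0=e_N+\alpha_0\langle\varphi_0,V_{\rm ext}\varphi_0\rangle-\operatorname{Tr}(qV_{\rm ext}q\gamma_0)\le e_N+C\alpha_0 .$$
Since $\mathcal E_0\ge-C\delta$ by (14), the bound (6) follows from (5).

For (b), fix $N$ and let $\psi_s$ be the normalization of $\varphi_s^{\otimes N}\prod_{i<j}\sigma_{ij}$. This state has no potential energy, and by (12) $\alpha_s+|\mathcal E_s|\to0$ as $s\to-\infty$. Take $|s|$ large, evolve to time zero, and apply (5).

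For (c), we approximate $\Phi=\varphi_0^{\otimes N}$ in norm by a correlated state, as suggested in [8]. Let $\ell=cN^{-1/2}$ with $c$ small. Put $f_\ell=\min(1,f/f(\ell))$, so that $1-f_\ell\le\varepsilon a|x|^{-1}1_{|x|\le\ell}$. Let $P=\prod_{i<j}f_\ell(x_i-x_j)$. Let $P_1$ omit the factors containing $x_1$, and $P_{12}$ those containing $x_1$ or $x_2$. From $1-\prod u_j\le\sum(1-u_j)$ we get
$$\|P\Phi\|^2\ge\tfrac12,\qquad \|P_{12}\Phi\|^2\le\|P\Phi\|^2+C\ell^2,\qquad \|q_1P\Phi\|^2\le\|(P_1-P)\Phi\|^2\le C(\varepsilon\ell+\ell^4).$$
Expanding $|\nabla_1(P\Phi)|^2$ and using $N\|\nabla f_\ell\|_1\le C\ell$, we also get
$$N^{-1}H_N[P\Phi]\le\|P_{12}\Phi\|^2f(\ell)^{-2}(E+C\varepsilon)+C\ell .$$
Thus $\Psi=P\Phi/\|P\Phi\|$ has $\alpha\le CN^{-3/2}$, and $|\mathcal E|\le CN^{-1/2}$ by (14). By (5) its depletion remains $O(N^{-1/2})$ at all times. Finally, $1-\langle\Phi,\Psi\rangle^2\le N\alpha$ gives $\|\Phi-\Psi\|\le CN^{-1/4}$. Since $\alpha_t^{1/2}$ is Lipschitz in the initial state, (c) follows.

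*Conclusion.* The GP equation describes a released condensate at all times, for every repulsive radial interaction with finite scattering length. For finite range and well prepared data, the depletion is of order exactly $1/N$, with an upper bound independent of time.

Two questions are not settled here. We have not proved the static estimate $\alpha_0+|e_N|=O(N^{-1})$ for trapped hard spheres; for their ground state we obtain (3) and the conditional rate (6). For product states we expect depletion $O(N^{-1})$, but have proved only $O(N^{-1/2})$.
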